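# REDUCING SPHERES, ISOLATED INTERVALS, AND DEHN SURGERY

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Wu proved that a reducible and an annular Dehn filling of a simple 3-manifold have distance at most 2. We extend this to an inequality for essential surfaces of every genus, with the best possible constant. We also lower the bound between a reducible and a Seifert fibered filling from 4 to the optimal value 2, provided the reducible filling is not itself Seifert fibered.

## §0. INTRODUCTION

A compact orientable 3-manifold $M$ is *simple* if it contains no essential sphere, disk, annulus or torus. Fix a torus component $T$ of $\partial M$. Write $M(\gamma)$ for the Dehn filling along a slope $\gamma$ on $T$, and $\Delta(\alpha,\beta)$ for the geometric intersection number of two slopes.

Suppose $M$ is simple and $M(\beta)$ is reducible. Wu [Wu3, Theorem 5.1] showed that $\Delta(\alpha,\beta)\le 2$ if $M(\alpha)$ is annular. This number cannot be lowered, and Lee [Le] has listed the manifolds that attain it. We enlarge the class of slopes $\alpha$ to which such a bound applies. Table 0.1 compares our results with the best earlier ones known to us.

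| Condition on $\alpha$ | Earlier bound | This paper |
|---|---|---|
| $M(\alpha)$ annular | 2 [Wu3] | 2 |
| $M(\alpha)$ toroidal | 3 [Oh, Wu2] | 3 |
| slope of the $n$ boundary curves of an essential surface $Q$ | about $-6\chi(Q)/n$ [GLi, BCSZ1] | $-3\chi(Q)/n$ |
| $M(\alpha)$ Seifert fibered | 4 [BCSZ2] | 2 |
| $M(\alpha)$ nonhyperbolic | 4 [BCSZ2] | 2, or 3 for one known family |

Table 0.1: Bounds for $\Delta(\alpha,\beta)$ when $M(\beta)$ is reducible and not Seifert fibered

The first three rows come from a single inequality.

**Theorem 1.4.** *Suppose $M$ is simple, and $M(\beta)$ is reducible and is not $S^1\times S^2$. Let $Q$ be a connected incompressible surface in $M$, not boundary parallel, with $n>0$ boundary curves of slope $\alpha$ on $T$ and $b$ boundary curves on $\partial M-T$. Then*
$$n\,\Delta(\alpha,\beta)\le -3\chi(Q)-b.$$

For a punctured annulus this reads $n\Delta\le 3n-2$, which gives Wu's theorem. For a punctured torus it gives $\Delta\le3$. Equality occurs in that case, so the constant 3 is optimal.

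A small Seifert fibered space usually contains no essential surface, and singular surfaces must be used instead. With these, Boyer, Culler, Shalen and Zhang obtained the bound 4 when $\beta$ is a strict boundary slope [BCSZ2, Corollary 1.5]. They conjectured that $M(\alpha)$ is hyperbolic whenever $\Delta(\alpha,\beta)>3$ [BCSZ2, Conjecture 1.8]. We show that Wu's bound 2 holds for Seifert fillings too.

**Theorem 5.2.** *Suppose $M$ is simple, $\partial M=T$, and $M(\beta)$ is reducible and is neither $S^1\times S^2$ nor $P^3\#P^3$. If $M(\alpha)$ is Seifert fibered, then $\Delta(\alpha,\beta)\le2$.*

This is sharp (Example 5.4). Combined with Kang's classification [Ka], it gives the following.

**Theorem 5.3.** *Suppose $M$ is simple, and $M(\beta)$ is reducible and is neither $S^1\times S^2$ nor $P^3\#P^3$. If $\Delta(\alpha,\beta)\ge3$, then $M(\alpha)$ is hyperbolic, unless $\Delta(\alpha,\beta)=3$, $M(\alpha)$ is toroidal, and $M$ is one of the manifolds of Eudave-Muñoz and Wu in Example 5.4.*

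This proves the conjecture of [BCSZ2] except when $M(\beta)$ is one of the two reducible Seifert fibered spaces. We have not settled those two cases; see Question 5.5.

Section 1 proves Theorem 1.4. Its induction is modelled on the tower arguments of one-relator group theory, as in Louder and Wilton [LW]. Section 2 studies connected sums of lens spaces by means of the characteristic subsurfaces of [BCSZ1]. Section 3 finds two stretches of the core of the filling that are parallel to no other stretch with the same orientation. It starts from a lemma on words due to Weinbaum [We] and Duncan and Howie [DH]. Section 4 deduces an inequality for singular surfaces. Section 5 applies it to singular disks and annuli with boundary on the core of $M(\alpha)$, in the spirit of Agol [A] and Lackenby [La].

**Notations and Conventions.** Throughout, $M$ is connected and simple, hence hyperbolic by Thurston's theorem. Embedded surfaces are orientable and properly embedded unless otherwise stated. We write $J$ for the filling solid torus of $M(\beta)$ and $K$ for its core. If $C$ is a set of disjoint curves or annuli on $\partial X$, then $X[C]$ is the result of attaching 2-handles to $X$ along $C$.

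## §1. REDUCING SPHERES AND ESSENTIAL SURFACES

Let $M$, $\beta$ and $Q$ be as in Theorem 1.4, and put $\Delta=\Delta(\alpha,\beta)$. Since $M$ is simple, $\chi(Q)<0$. The inequality is then clear for $\Delta=0$, so assume $\Delta>0$.

Choose a reducing sphere $\widehat P$ in $M(\beta)$ meeting $K$ in the least possible number $p$ of points. Then $P=\widehat P\cap M$ is essential and $p\ge3$. Isotope $Q$ so that $\partial P$ and $\partial Q$ meet minimally and every component of $P\cap Q$ is essential in both surfaces.

The disks of $\widehat P\cap J$ are the *vertices*. They are labelled by $\mathbb Z/p$ in order along $K$, and each has a sign recording the direction in which $K$ crosses $\widehat P$. The arcs of $P\cap Q$ are the *edges*. Each vertex carries $n\Delta$ ends of edges.

A *band* is a maximal family of edges parallel in $Q$, together with the rectangles between them. It has two *borders* on $\partial Q$, along which the labels are consecutive. The band is *direct* if the labels increase in the same direction along both borders, and *reversing* otherwise. Direct edges join vertices of equal sign, and reversing edges join vertices of opposite sign.

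A band *meets $x$ twice* if at least two ends of its edges lie on the vertex $x$. In that case $x$ occurs on both borders. Indeed, if a label repeats on one border, then every label occurs on both.

**Lemma 1.1.** *There are at most $-3\chi(Q)-b$ bands.*

*Proof.* Cut $Q$ along one edge from each of the $B$ bands. Suppose a piece $F$ has $s_F$ sides coming from edges and contains $b_F$ of the curves on $\partial M-T$. Then $2B=\sum s_F$ and $\chi(Q)+B=\sum\chi(F)$, so
$$-3\chi(Q)-B=\sum\,(s_F-3\chi(F)).$$
A disk piece has $s_F\ge3$ and $b_F=0$. Any other piece has $s_F\ge1$ and $\chi(F)\le\min(0,1-b_F)$. So each summand is at least $b_F$. $\square$

The next lemma is a form of the facts about Scharlemann cycles in [Wu1].

**Lemma 1.2.** *There is a set $S$ of vertices, either empty or consisting of the two ends of a reversing edge, such that no reversing band meets a vertex outside $S$ twice.*

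*Proof.* Call a rectangle of a reversing band a *fold* if both of its edges join the same pair $y,y+1$. Extending its corners radially to $K$ gives a Möbius band, whose boundary is a circle $C\subset\widehat P$ through $y$ and $y+1$.

Suppose one side of $C$ contains $k$ other vertices. That side and the Möbius band form a projective plane, which can be perturbed to meet $K$ in at most $k+1$ points. The boundary of its neighborhood is a reducing sphere, because $M(\beta)\ne P^3$. Hence $2k+2\ge p$. So each side of $C$ contains exactly $(p-2)/2$ vertices.

Suppose a second fold, with circle $C'$, has a different pair of vertices. Then $C'$ lies in the closure of one side of $C$. The other side of $C$, together with a vertex of $C$ not on $C'$, lies on one side of $C'$. That side contains too many vertices. So all folds have the same pair, which we take as $S$. If there are no folds, put $S=\emptyset$.

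Suppose a reversing band meets $x$ twice. The part of the band between an edge with $x$ on one border and an edge with $x$ on the other has labels symmetric about its middle. The middle is not an edge, since a reversing edge is not a loop. So it is a fold.

If $x\notin S$, the band has a rectangle on each side of this fold. The three rectangles give a larger Möbius band, whose boundary $C''$ passes through $y-1$ and $y+2$ and is disjoint from $C$. The side of $C''$ away from $C$ contains at most $(p-2)/2-2$ vertices. As above we obtain a reducing sphere meeting $K$ fewer than $p$ times, a contradiction. $\square$

**Lemma 1.3.** *Some vertex outside $S$ is not met twice by any direct band.*

*Proof.* Suppose not. Choose a point $\infty\in\widehat P$ away from the vertices and the direct edges. If $S\neq\emptyset$, take it on the edge given by Lemma 1.2.

For a set $\mathcal E$ of direct bands, let $G(\mathcal E)$ be the graph on $\widehat P$ formed by all the vertices and the edges of $\mathcal E$. The vertices of a component $\Lambda$ have equal signs, so at most one of them is in $S$. The *hull* of $\Lambda$ is the complement of the region of $\widehat P-\Lambda$ containing $\infty$. It contains no vertex of $S-\Lambda$.

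Call a vertex *$\mathcal E$-straight* if some band of $\mathcal E$ meets it twice. Call $(\mathcal E,\Lambda)$ a *web* if

(i) $\Lambda$ has a vertex outside $S$, and all such vertices are $\mathcal E$-straight;

(ii) the hull of $\Lambda$ contains no vertices except those of $\Lambda$.

Webs exist: take all direct bands, and an innermost component having a vertex outside $S$. Choose a web whose vertex set $\mathcal V$ has the least cardinality $v$. Then $v\ge2$, since $P$ contains no trivial loop.

Orient the edges of each band from one border to the other, and order them by increasing labels. For $x\in\mathcal V$, let $x^+$ be the next vertex of $\mathcal V$ along $K$. An edge of $G(\mathcal E)$ has both ends in $\mathcal V$ or neither. So if an edge $(x,y)$ of $\Lambda$ is followed in its band by another edge of $\Lambda$, the first such edge is $(x^+,y^+)$. Call it the *successor* of $(x,y)$. Let $\Lambda_0$ consist of $\mathcal V$ and the edges that have successors.

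**Claim.** *$\Lambda_0$ is connected.*

*Proof.* Otherwise let $C$ be the vertex set of a component, and $1_C$ its indicator function. There is a nonconstant function $h:\mathcal V\to\mathbb R$ with
$$h(x^+)-h(x)=1_C(x)-|C|/v .$$
The difference $h(y)-h(x)$ is the same for an edge $(x,y)$ and its successor. It therefore depends only on the band. Let $\mathcal E'$ be the set of bands of $\mathcal E$ meeting $\Lambda$ for which it vanishes.

A band that meets $x$ twice has an edge entering $x$ and an edge leaving $x$. So an $\mathcal E$-straight vertex at which $h$ has a weak local maximum or minimum on $\Lambda$ is $\mathcal E'$-straight.

Call a component of $G(\mathcal E')$ in $\Lambda$ *good* if it misses $S$ and its vertices are $\mathcal E'$-straight. One of the two extreme levels of $h$ misses $S$, and the components at that level are good. Choose a good component $\Lambda'$ whose hull has the fewest vertices. Note that $h$ is constant on $\Lambda'$.

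Suppose a region of $\widehat P-\Lambda'$ inside the hull contains a nonempty set $Z$ of vertices. Then $Z\subset\mathcal V-S$, and all neighbors of $Z$ in $\Lambda$ lie in $Z\cup\Lambda'$. The function $h$ attains its maximum or its minimum over $Z\cup\Lambda'$ at a vertex of $Z$. The component of that vertex is good and has a smaller hull, which is impossible.

So $(\mathcal E',\Lambda')$ is a web. It has fewer than $v$ vertices, since $h$ is nonconstant. This contradiction proves the claim. $\square$

Let $D\subset\widehat P$ be a disk neighborhood of the hull of $\Lambda$, and let $t$ be a spanning tree of $\Lambda_0$. Each edge of $t$ is joined to its successor by a strip in $Q$, which meets $D$ only in these two edges. Extend the strips radially to $K$. Together with $K$ they form a copy of $t\times[0,1]$, running from one side of $D$ to the other.

A regular neighborhood $Y\supset J$ of the union of $D$ and this complex is therefore a solid torus. In it $K$ has winding number $v\ge2$. Thus $\partial Y$ is incompressible in $Y\cap M$ and is not parallel to $T$.

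Since $M$ is simple, $M(\beta)-\operatorname{Int}Y$ is either a collar of a boundary torus or a solid torus. So $M(\beta)$ is a solid torus or a union of two solid tori. Being reducible, it is $S^1\times S^2$, contrary to hypothesis. $\square$

**Theorem 1.4.** *Under the hypotheses above, $n\,\Delta(\alpha,\beta)\le-3\chi(Q)-b$.*

*Proof.* By Lemmas 1.2 and 1.3, some vertex is not met twice by any band. Its $n\Delta$ ends of edges lie in distinct bands. Apply Lemma 1.1. $\square$

**Corollary 1.5.** *Suppose $M(\beta)$ is reducible and is not $S^1\times S^2$. Then $\Delta(\alpha,\beta)\le2$ if $M(\alpha)$ is reducible, $\partial$-reducible or annular, and $\Delta(\alpha,\beta)\le 3$ if it is toroidal.*

*Proof.* Take the first of these four types that occurs. Choose an essential surface $F$ of that type in $M(\alpha)$ meeting the core in the least number $n$ of points. Then $n>0$, and $Q=F\cap M$ is incompressible and not boundary parallel. Theorem 1.4 gives $n\Delta\le3n-3\chi(F)-|\partial F|$. $\square$

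## §2. TUBES IN PUNCTURED LENS SPACES

The slope $\beta$ is *singular* if some closed essential surface in $M$ compresses in $M(\beta)$ but stays incompressible in $M(\gamma)$ whenever $\Delta(\gamma,\beta)>1$. In Sections 2–4 we assume:

$(*)$ *$\partial M=T$, the manifold $M(\beta)$ is a connected sum of two nontrivial lens spaces other than $P^3\#P^3$, and $\beta$ is not singular.*

Let $P$ be an essential surface of slope $\beta$ with the least number $p$ of boundary curves. By [BCSZ2, Propositions 4.1 and 4.2], $P$ caps off to a reducing sphere $\widehat P$, and no closed essential surface in $M$ is disjoint from $P$. In particular $p$ is even and $p\ge4$.

The surface $P$ cuts $M$ into $X_1$ and $X_2$, and it cuts $T$ into annuli called *gaps*. Attaching 2-handles along the gaps of $X_i$ gives a punctured lens space $\widehat X_i$. Since $\widehat P$ is simply connected, a path across a gap determines an element of $\pi_1\widehat X_i$.

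The following lemma comes from [CGLS, §2.1]; see also the proof of [BCSZ2, Lemma 4.5].

**Lemma 2.1.** *If $C$ is a proper subset of the gaps of $X_i$, then $X_i[C]$ is a handlebody. Every gap gives a generator of $\pi_1\widehat X_i$.*

*Proof.* Choose a gap $g\notin C$. Push $P\cup g$ into $X_i$ and compress it inwards as far as possible. The resulting surface is disjoint from $P$ and has fewer than $p$ boundary curves, so no component is essential. It therefore consists of spheres and of annuli parallel to the other gaps.

Hence $X_i$ is a handlebody in which the gaps other than $g$ form a primitive set. Attaching 2-handles along all of them gives a solid torus. So the arc of $K$ belonging to $g$ is a core of the lens space. $\square$

A *tube* is a product $E\times I\subset X_i$, where $E$ is a disk with holes, such that $E\times\partial I$ is its intersection with $P$ and the holes give gaps. Its two *ends* are the disjoint disks in $\widehat P$ obtained by capping the holes. Each end contains at most $p/2$ vertices.

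A *singular rectangle* is a map of a square into $X_i$ sending two opposite sides into $P$ and the other two across gaps. It is *essential* if, in the universal cover, the latter two sides lie in different lifts of gaps.

**Lemma 2.2.** *Either $X_i$ is a twisted $I$-bundle with $\partial I$-bundle $P$, or its gaps lie in disjoint tubes such that every essential singular rectangle is homotopic into one of them. In the second case, if there is only one tube, its complement is a solid torus around which the frontier annulus winds $r\ge3$ times.*

*Proof.* Let $A\subset X_i$ be an incompressible annulus with $\partial A\subset P$, not parallel into $P$. Its boundary curves bound disjoint disks $D_0,D_1\subset\widehat P$. It cuts $\widehat X_i$ into a piece $\widehat N$ bounded by $D_0\cup A\cup D_1$ and a piece $Z$ bounded by a torus. We first show that $N=\widehat N\cap M$ is a tube.

Suppose $\widehat N$ is not a ball. Then it is a punctured copy of the lens space, and $\partial\widehat N$ is a reducing sphere. By minimality $Z$ misses $K$, so $Z$ is a solid torus. Comparing first homology shows that $A$ winds once around $Z$. Then $A$ is parallel into $P$, which was excluded.

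So $\widehat N$ is a ball. By Lemma 2.1, each of its $k\ge1$ gaps runs from $D_0$ to $D_1$.

Let $C$ be a proper subset of these gaps. By Lemma 2.1, $N[C]\cup_AZ$ is a handlebody. The annulus $A$ is incompressible in $N[C]$, since it links a remaining arc of $K$. It is incompressible in $Z$, since $H_1(\widehat X_i)$ is finite. Hence $N[C]$ is a handlebody and $Z$ is a solid torus, around which $A$ winds $r=|\pi_1\widehat X_i|\ge2$ times.

An incompressible annulus in a handlebody is $\partial$-compressible, and the $\partial$-compressing disk cannot lie in $Z$. So $A$ is primitive in $N[C]$, and $N[C\cup\{A\}]$ is a handlebody.

We now use a theorem of Gordon [Go, Theorem 2]. It concerns $k+1$ disjoint curves on a handlebody of genus $k$ such that attaching 2-handles along any proper subset gives a handlebody. It says that the curves bound a planar surface $F$, and that the handlebody is $F\times I$ with $F=F\times 1$. Applied to $A$ and the gaps of $N$, it shows that $N$ is a tube.

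By characteristic submanifold theory [JS, Jo], $X_i$ contains an $I$-bundle with the following properties. It meets $P$ in its $\partial I$-bundle, the gaps are vertical in it, its frontier consists of annuli as above, and every essential singular rectangle is homotopic into it. Choose one with the fewest frontier annuli.

Each frontier annulus bounds a tube. This tube must be the adjacent component of the $I$-bundle, since otherwise it could be added to that component. If there is no frontier, $X_i$ is a twisted $I$-bundle. Finally, a single tube with $r=2$ also makes $X_i$ a twisted $I$-bundle. $\square$

By $(*)$, at most one $X_i$ is a twisted $I$-bundle. If neither is, put $\Sigma=P$ and $X=X_1\sqcup X_2$. If one is, say $X_2$, let $\Sigma$ be its one-sided zero section and put $X=X_1$.

In both cases $X$ is $M$ cut along $\Sigma$. We recover $M$ by identifying the copies of $P$ in $\partial X$ by a free involution $\tau$, which extends freely over the caps. The curves $\partial\Sigma$ cut $T$ into $m\ge2$ gaps, all lying in tubes. We say the configuration is *special* if $\Sigma$ is one-sided and there is only one tube.

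The *letter* of a gap, crossed in a given direction, is the tube end through which it enters. Going once along $K$ we read a cyclic word $w$ of length $m$.

In the universal cover of $M$, call the lifts of $\Sigma$ *walls* and the lifts of $T$ *sheets*. Fix a sheet $H$. It crosses walls $W_i$, $i\in\mathbb Z$, in order, and these are distinct by Lemma 2.1. We call $i$ the *label* of the crossing. Labels on other sheets are then defined modulo $m$.

A *companion* of an interval $I=[j,k]$ of labels is a sheet $H'\ne H$ crossing $W_j,\dots,W_k$. It is *direct*, with *shift* $s\in\mathbb Z/m$, if it crosses each $W_i$ at its label $i+s$. It is *reversed* if it crosses $W_i$ at its label $c-i$, for some constant $c$. A direct companion with shift $0$ is a *loop*. Let $\mathcal C(I)$ consist of $H$ and the companions of $I$.

By Lemma 2.2, two sheets cross the same two consecutive walls if and only if they pass through the same lift of a tube between them. In particular they read the same letter there.

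**Lemma 2.3.** *Let $I$ have positive length, let $i\in I$, and regard a side of $W_i$ as the universal cover of $P$. There is a disk $D(I)\subset\widehat P$ with at most $p/2$ vertices such that $\mathcal C(I)$ is the set of sheets meeting one component of the preimage of $D(I)\cap P$. The disks at different walls correspond under $\tau$ and the product structures of the tubes. If $I\subset I'$, then $D(I')\subset D(I)$ up to isotopy.*

*Proof.* For a single gap, take the end of its tube. To add a gap at a wall $W_k$, we must intersect the sets of sheets given by two disks $D,D'$. Both contain the vertex $x$ belonging to $H$.

If either disk has only one vertex, the intersection is $\{H\}$. Otherwise make their boundaries geodesic in a hyperbolic metric on $P$ with geodesic boundary. The two lifts are convex, so their intersection is connected. It covers the punctured component $R$ of $D\cap D'$ containing $x$.

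The complementary disks of $D$ and $D'$ each contain at least $p/2$ vertices, and neither contains $x$. So they intersect. Their union is then connected, and hence $R$ is a disk. Carry $R$ back through the tubes. $\square$

The vertices of $D(I)$ correspond to the label functions $i+s$ and $c-i$ that occur in $\mathcal C(I)$. This has two consequences.

(2a) An interval of positive length that has a companion has one which is not a loop.

(2b) If $I\subset I'$ and their disks have equally many vertices, then $\mathcal C(I)=\mathcal C(I')$.

**Lemma 2.4.** *No sheet other than $H$ crosses all the walls $W_i$.*

*Proof.* The disks for the intervals $[-k,k]$ stabilize as $k\to\infty$. If the lemma fails, the limit disk $D$ at $W_0$ has between $2$ and $p/2$ vertices. So $\partial D$ is essential and not peripheral in $P$.

The tubes carry $D$ to the limit disk at $W_m$, which is $D$ again. Thus $\partial D$ gives an element $\gamma\in\pi_1M$ fixing $W_0$, and there is an element $g$ translating the line of walls $W_i$ with $g\gamma g^{-1}=\gamma^{\pm1}$.

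The elements $\gamma$ and $g^2$ generate $\mathbb Z^2$, so they stabilize a sheet. That sheet crosses the walls on the axis of $g^2$, including $W_0$. Hence $\gamma$ is peripheral in $P$, a contradiction. $\square$

**Lemma 2.5.** *If $I$ has a reversed companion with labels $c-i$, then $I$ and $c-I$ have no gap in common modulo $m$. In particular, $I$ has length at most $m/2$.*

*Proof.* Otherwise we can change $c$ by a multiple of $m$ so that $I\cap(c-I)$ has positive length. This interval is symmetric about $c/2$.

If $c/2$ is the middle of a gap, that gap has the same letter in both directions, which is absurd. So $i=c/2$ is a label and $[i-1,i+1]\subset I$.

On one side of $W_i$, the two sheets belong to vertices $y$ and $\tau y$. On the other side they belong to $\tau y$ and $y$. So $y$ and $\tau y$ lie in one tube end $D$, and in one component $R$ of $D\cap\tau D$. Here we take $\partial D$ geodesic in a $\tau$-invariant metric. Then $\tau R=R$. But $R$ is a disk and $\tau$ has no fixed point, contradicting Brouwer's theorem. $\square$

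A *polygon* is a null-homotopic loop in $X$ made of paths across gaps, called *corners*, alternating with paths in the copies of $P$, called *sides*. A side is *even* if the two corners at its ends leave it through the same tube end. It is *blocked* if, in the universal cover, these two corners lie in different lifts of tubes.

**Lemma 2.6.** *(1) A triangle has no even side.*

*(2) A pentagon has at most four even sides.*

*(3) In the special configuration, no two adjacent sides of a quadrilateral are both even and blocked.*

*Proof.* The corners at the ends of an even side run through one tube in opposite directions around the loop. They cancel in $\pi_1\widehat X_i$. So (1) follows from Lemma 2.1, and (2) follows by parity.

For (3), each corner represents $\pm1\in\mathbb Z/r$, with $r\ge3$, and the four corners sum to zero. So if two adjacent sides are even, all four are.

Consider the tree whose nodes are the lifts of the tube and of the solid torus $Z$ to the universal cover of $X$. The corners give tube nodes $q_1,\dots,q_4$. Each lift of $P$ spans a subtree, in which successive tube nodes are met through opposite ends. Hence an even blocked side gives a geodesic of length at least 4.

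Consecutive sides lie in different walls, and two walls share at most one tube node. So consecutive geodesics overlap in at most one edge. Four such geodesics of length at least 4 cannot close up in a tree. Hence some side is not blocked, say $q_4=q_1$.

The sides $q_1q_2$ and $q_3q_4$ then lie in the same wall. The nodes $q_2$ and $q_3$ are both adjacent to this wall and to the different wall containing the side $q_2q_3$. So $q_2=q_3$. Two opposite sides are therefore not blocked. $\square$

## §3. ISOLATED INTERVALS

Write $I\approx I+s$ if some deck transformation takes $W_{i+s}$ to $W_i$ for all $i\in I$. Equivalently, $m\mid s$ or $I$ has a direct companion with shift $s$. This is an equivalence relation, it passes to subintervals, and equivalent intervals spell the same word. Call $I$ *isolated* if $I\approx I+s$ implies $m\mid s$.

A cyclic word is *primitive* if it is not a proper power.

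**Lemma 3.1** ([We, DH]). *A primitive cyclic word of length at least 2 can be cut into two subwords, each of which occurs in it only once. If the letters are ordered, the subwords can be taken to begin with the least and the greatest letter that occur.*

*Proof.* Let $R_i$ be the infinite periodic word read from position $i$. These words are distinct. Cut at the positions $x$ and $x'$ where $R_i$ is lexicographically least and greatest.

If the subword from $x$ to $x'$ recurred with a nonzero shift $s$, then $R_x<R_{x+s}$ would imply $R_{x'}<R_{x'+s}$, which is false. The other subword is treated in the same way. $\square$

Let $d_0$ be the least period of $w$. It divides $m$.

**Proposition 3.2.** *There are $\varepsilon\in\{0,1\}$ and labels $y<y'<y+m$ such that*
$$U=[y,\,y'+\varepsilon]\quad\text{and}\quad V=[y',\,y+m+\varepsilon]$$
*are isolated, and one of the following holds.*

*(1) $\varepsilon=0$, and neither $U$ nor $V$ has a companion.*

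*(2) $\varepsilon=0$, and $U$ and $V$ both have length at least 2.*

*(3) The configuration is special, and if $\varepsilon=1$ then $d_0\mid y'-y$.*

*Proof.* Suppose first that some tube contains only one gap. Take this gap as $U$. It has no companion. The labels of a non-loop companion of $V$ would span $m-1$ gaps, none of them $U$. So that companion would be $V$ reversed, contrary to Lemma 2.5. By (2a), conclusion (1) holds.

From now on every tube has at least two gaps. If the configuration is not special, there are at least two tubes, and $m\ge4$.

CASE 1. $d_0=m$.

In the special configuration, Lemma 3.1 gives (3) with $\varepsilon=0$. Suppose the configuration is not special. If two letters each occur exactly once in $w$, separate them by cutting $w$ into two subwords of length at least 2. Otherwise each tube has a letter occurring at least twice. Take two such letters as least and greatest in Lemma 3.1. Either way (2) holds.

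CASE 2. $d_0<m$.

In the special configuration, put $\varepsilon=1$ and $Z_0=\mathbb Z$. Otherwise put $\varepsilon=0$, and let $Z_0$ be the set of labels whose two adjacent gaps lie in different tubes. In the latter case $d_0\ge2$.

Let $d_0\mid d\mid m$ with $d<m$, and write $B_y=[y,y+d+\varepsilon]$. A *frame of step $d$* is a coset $Y\subset Z_0$ of $d\mathbb Z$ such that

(a) for $y\in Y$, the relation $B_y\approx B_y+s$ implies $d\mid s$;

(b) the blocks $B_y$, $y\in Y$, are not all equivalent.

**Claim.** *Let $Z\subset Z_0$ be nonempty and invariant under $d\mathbb Z$. Let $y^+$ be the successor of $y$ in $Z$, and put $J_y=[y^+,y+d+\varepsilon]$. Suppose that, for each $y\in Z$,*

*(i) $J_y$ has positive length, and $J_y\approx J_y+s$ implies $d\mid s$;*

*(ii) no reversed companion of $J_y$ has a label interval avoiding all the gaps of $J_y+d\mathbb Z$.*

*Then $Z$ contains a frame of step $d$.*

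*Proof.* Since $J_y\subset B_y$, condition (a) holds for every coset in $Z$. If none is a frame, then $B_y\approx B_y+d$ for all $y\in Z$. So $B_y$ and $J_y$ have direct companions with every nonzero shift in $d\mathbb Z/m\mathbb Z$.

A reversed companion of $J_y$ would be a reversed companion for each of these sheets too. Lemma 2.5 and (ii) show that there is none.

Therefore the disks of $J_y$, $B_y$ and $B_{y^+}$ all have exactly $m/d\ge2$ vertices. As $J_y\subset B_y\cap B_{y^+}$, (2b) gives $\mathcal C(B_y)=\mathcal C(B_{y^+})$ for every $y\in Z$. This contradicts Lemma 2.4. $\square$

We first apply the Claim with $d=d_0$ and $Z=Z_0$. In the special configuration, $J_y$ spells a full period of $w$, so (i) and (ii) hold.

Otherwise $J_y$ spells a period with one maximal run $\rho$ of gaps from a single tube deleted. Since $J_y$ contains a gap from another tube, (ii) holds.

For (i), suppose $w_i=w_{i+s}$ for all gaps $i\in\mathbb Z/d$ outside $\rho$. Counting the gaps in the tube of $\rho$ shows that $\rho+s$ also lies in that tube. So membership in that tube has period $\gcd(s,d)$, and $\rho$ is shorter than this period. Each orbit of $i\mapsto i+s$ thus meets $\rho$ at most once, and $w$ is constant on the orbit. Hence $d\mid s$.

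So frames exist. Take a frame $Y$ whose step $d$ is greatest. The classes of its blocks form a nonconstant cyclic word. We claim that this word is primitive.

If it is not, it has least period $k\ge2$ with $d'=kd<m$. Apply the Claim with step $d'$ and $Z=Y$. Now $J_y$ is a union of $k-1$ consecutive blocks. These determine the remaining block of a period by counting, so (i) follows from (a).

For (ii), $J_y$ has $(k-1)d+\varepsilon$ gaps, while the spaces between its translates by $d'\mathbb Z$ have $d-\varepsilon$ gaps. So a failure of (ii) requires $\varepsilon=0$ and $k=2$, with the reversed interval filling one of these spaces. The first gap of $J_y$ is then in the same tube as the last gap of such a space. This contradicts $Y\subset Z_0$.

The Claim now gives a frame of step $d'>d$, which is impossible. So the word of blocks is primitive.

Lemma 3.1 and (a) give $y,y'\in Y$ for which $U$ and $V$ are isolated. Since $d_0\mid y'-y$, conclusion (2) or (3) holds. $\square$

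## §4. SINGULAR SURFACES

**Theorem 4.1.** *Assume $(*)$. Let $f:(Q,\partial Q)\to(M,T)$ be a map of a compact connected surface such that no essential simple arc of $Q$ is homotopic, rel endpoints, into $T$. Put $N=\sum_c|f(c)\cdot\beta|$, summed over the components $c$ of $\partial Q$. If $N>0$, then*
$$N\le-3\chi(Q).$$
*The inequality is strict if $f(c)\cdot\beta=0$ for some $c$.*

The curves $f(c)$ need not be simple, and they may have different slopes. The proof occupies this section.

Homotope $f$ to be transverse to $\Sigma$, with $f(\partial Q)$ meeting $\partial\Sigma$ minimally. The arcs of $f^{-1}(\Sigma)$ are the *edges*. Each label in $\mathbb Z/m$ occurs at $N$ ends of edges.

Cut $Q$ along the edges into *faces*, ignoring the closed curves of $f^{-1}(\Sigma)$. A face $F$ has $s_F$ corners and $s_F$ sides, and
$$-\chi(Q)=\sum_F\big(s_F/2-\chi(F)\big).\tag{4a}$$
There is no disk face with one corner, since a gap joins distinct walls. So every edge is essential in $Q$.

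Disk faces with two corners contribute nothing to (4a). They join the edges into *bands*, where a band may be a single edge. By the hypothesis on $f$, the two borders of a band lift to distinct sheets crossing the same walls. By Lemma 2.4, no band closes up.

Each border thus has a label interval $I$, of which the other sheet is a companion. Let $I^+\supset I$ be the maximal interval along which it is a companion. We call the band direct, reversed or a loop according to the type of this companion.

A band has two *ends*, each a side of one of the remaining faces. An end is *even* if the two sheets read the same letter just beyond it. It is *blocked* if it is also an end of $I^+$. For disk faces this agrees with the terminology of Lemma 2.6. Both ends of a loop are even.

A *tip* is a pair consisting of an end and a border of a band. Each corner of a remaining face is adjacent to two tips.

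Take $U$ and $V$ from Proposition 3.2. The *marks* are the terms of the periodic sequence
$$\dots,\ y,\ y+\varepsilon,\ y',\ y'+\varepsilon,\ y+m,\ y+m+\varepsilon,\ \dots$$
Let $u(I)$ be half the number of marks in $I$, counted with multiplicity. A full set of residues modulo $m$ has weight 2, and a single label has weight at most 1. If $I,I'$ denote the two borders of a band, then
$$2N=\sum_{\text{bands}}\big(u(I)+u(I')\big).\tag{4b}$$

In case (1) of Proposition 3.2, no tip is charged. In cases (2) and (3), a tip is *charged* if one of the following holds.

(A) Its end is even and blocked, and its label is a mark.

(B) Its band is a loop, and $I^+$ contains a translate $[a,b]$ of $U$ or $V$ by a multiple of $m$. Moreover, either it is the initial tip of $I$ and $a\in I$, or it is the terminal tip and $b\in I$.

Charged tips lie on even ends. In (B), the interval $I^+$ contains an isolated interval. So it has a reversed companion by (2a), and its length is at most $m/2$ by Lemma 2.5.

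**Lemma 4.2.** *A band with $c$ charged tips satisfies $u(I)+u(I')\le2+c/2$.*

*Proof.* In case (1), no border contains $U$ or $V$, so each has weight at most 1. Assume case (2) or (3). We may also assume that $I$ has positive length.

Suppose the band is reversed. By Lemma 2.5, the labels on each border are distinct modulo $m$, and the two borders share no gap. A label common to both borders must then occur at both endpoints of a single edge, and this edge must be an end of the band.

That end is blocked, again by Lemma 2.5. It is even, because the gaps on the two sides of the label are read with the same letter from it. If the label is a mark, both tips of this end are charged. They pay for counting its weight, which is at most 1, a second time. All other labels are counted at most once.

Suppose the band is direct. We show that $u(I)\le1+c_I/2$, where $c_I$ is the number of charged tips on the border $I$.

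If $I^+$ contains a translate $[a,b]$ of $U$ or $V$, the band is a loop, since $U$ and $V$ are isolated. As $I^+$ has length at most $m/2$, it contains only the four marks in $[a,b]$. The middle two weigh 1 together. Each outer one that lies in $I$ gives a tip of type (B).

Otherwise, suppose $u(I)>1$, so that $I$ contains three consecutive marks. If $\varepsilon=0$, then $I$ contains a translate of $U$ or $V$, which is now excluded. So $\varepsilon=1$, and $I$ has length at least $d_0$. The shift is therefore a multiple of $d_0$, and both ends are even.

The marks are the endpoints of the translates of the gaps $[y,y+1]$ and $[y',y'+1]$. The interval $I^+$ contains at most one of these gaps, which accounts for weight at most 1. Any other mark in $I$ belongs to a gap just outside $I^+$. It therefore gives a tip of type (A). $\square$

**Lemma 4.3.** *If both tips at a corner are charged, then the configuration is special and both adjacent ends are blocked.*

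*Proof.* Let the corner be the gap $[g,g+1]$, with the border $I_-$ ending at $g$ and the border $I_+$ starting at $g+1$. It suffices to show that both ends are blocked and that case (2) of Proposition 3.2 does not hold.

Suppose both tips have type (A). Then both ends are blocked, and $g$ and $g+1$ are marks. This is impossible in case (2).

Otherwise, by symmetry, the tip of $I_+$ has type (B), with interval $[a,b]$. Then $I_+^+\supset[g+1,b]$, and every mark not exceeding $g$ is at most $b-m$.

If the other tip has type (A), then $g\le b-m$. So $m-1\le b-g-1\le m/2$. Thus $m=2$, which excludes case (2), and $I_+^+$ cannot contain the corner. Both ends are blocked.

If the other tip has type (B), with interval $[a',b']$, then $b'\le b-m$. So $[a',b]$ has length at least $m+(b'-a')$. It is covered by $I_-^+$, the corner and $I_+^+$, whose lengths sum to at most $m+1$. Hence $b'-a'=1$, which excludes case (2), and neither maximal interval contains the corner. $\square$

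*Proof of Theorem 4.1.* Let $F$ be a face other than a disk with two corners, and let $c_F$ be the number of charged tips on its sides. We claim that
$$c_F\le4s_F-12\chi(F).$$
Always $c_F\le2s_F$. This proves the claim if $F$ is a disk with $s_F\ge6$, and proves it strictly if $F$ is not a disk. Three kinds of disk remain.

- For a triangle, $c_F=0$ by Lemma 2.6(1).
- For a quadrilateral, each corner has at most one charged tip, by Lemmas 4.3 and 2.6(3). So $c_F\le4$.
- For a pentagon, $c_F\le8$ by Lemma 2.6(2).

Each band supplies two sides of these faces. By (4b), Lemma 4.2 and (4a),
$$2N\le\sum_F\Big(s_F+\frac{c_F}2\Big)\le\sum_F\big(3s_F-6\chi(F)\big)=-6\chi(Q).$$
A boundary curve with $f(c)\cdot\beta=0$ lies in a face that is not a disk, and then the inequality is strict. $\square$

## §5. SEIFERT FIBERED SURGERY AND REDUCIBLE SURGERY

**Theorem 5.1.** *Assume $(*)$ and $\Delta=\Delta(\alpha,\beta)\ge3$. Let $\kappa\in\pi_1M(\alpha)$ be the class of the core of the filling. Then $\kappa$ has infinite order, and $g\kappa^ag^{-1}\in\langle\kappa\rangle$ with $a\ne0$ implies $g\in\langle\kappa\rangle$.*

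*Proof.* Consider maps $(Q,\partial Q)\to(M,T)$ of connected planar surfaces. Call a boundary curve *ordinary* if its class in $H_1(T)$ is a nonzero multiple of $\alpha$, and *distinguished* if its class is not a multiple of $\alpha$. Curves that are null-homotopic in $T$ will always be capped off.

The map has *type 1* if it has exactly one distinguished curve. It has *type 2* if it has exactly two, and an arc joining them is not homotopic in $M(\alpha)$, rel endpoints, into the filling solid torus. By transversality, a failure of the first assertion gives a map of type 1. If the first holds, a failure of the second gives a map of type 2.

Take a map of type 1 if there is one, and of type 2 otherwise, with the least number $n$ of ordinary curves. Then $n\ge1$, since $M$ is hyperbolic. We show that it satisfies the hypothesis of Theorem 4.1.

Suppose an essential arc is homotopic into $T$. Homotope it into $T$ and cut $Q$ along it.

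If the arc joins different boundary curves, they are not both distinguished. They merge, giving a map of the same type with smaller $n$.

Otherwise $Q$ falls into two pieces, and one boundary curve splits into two. Each piece contains at least one unsplit boundary curve. There are two possibilities.

- Suppose one piece contains no unsplit distinguished curve. If its new curve is distinguished, this piece has type 1 and fewer than $n$ ordinary curves. If not, the other piece has the original type and fewer than $n$ ordinary curves.
- Suppose each piece contains an unsplit distinguished curve. Then we are in type 2, and the split curve was ordinary. Both new curves are distinguished, since there is no map of type 1. An arc joining the original distinguished curves is a product of such arcs in the two pieces, up to paths in $T$. So one piece has type 2 and fewer than $n$ ordinary curves.

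Every outcome contradicts our choice, so Theorem 4.1 applies.

In type 1 it gives $n\Delta\le N\le3(n-1)$, which is impossible.

In type 2 it gives $n\Delta\le N\le3n$. Hence $N=n\Delta=3n$, and the distinguished curves have zero intersection with $\beta$. But then the inequality of Theorem 4.1 is strict, a contradiction. $\square$

**Theorem 5.2.** *Suppose $\partial M=T$, and $M(\beta)$ is reducible and is neither $S^1\times S^2$ nor $P^3\#P^3$. If $M(\alpha)$ is Seifert fibered, then $\Delta(\alpha,\beta)\le2$.*

*Proof.* Assume $\Delta(\alpha,\beta)\ge3$. By Corollary 1.5, $M(\alpha)$ is irreducible. It is atoroidal, since a reducible filling and a toroidal Seifert filling have distance at most 2 [Ka, Corollary 1.3]. Also $b_1(M)=1$, since otherwise a reducible filling and a nonhyperbolic filling have distance at most 1 [BGZ, Proposition 5.1].

Suppose $\beta$ is singular, for a closed surface $F$. Then $F$ has genus at least 2 and is incompressible in $M(\alpha)$, so it is horizontal. The base orbifold is a sphere with three cone points, so $F$ is nonseparating. This contradicts $b_1(M)=1$. Thus $\beta$ is not singular.

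By [CGLS, Theorem 2.0.3 and Addendum 2.0.4], in the form given in [BCSZ2, Theorem 3.2], a reducible filling along a nonsingular slope with $b_1(M)=1$ is $S^1\times S^2$ or a connected sum of two nontrivial lens spaces. Hence $(*)$ holds.

By Theorem 5.1, $\pi_1M(\alpha)$ is infinite. So a regular fiber $h$ generates an infinite cyclic normal subgroup. Since $h$ commutes with $\kappa^2$, Theorem 5.1 gives $h=\kappa^a$ with $a\ne0$. Every element conjugates $h$ to $h^{\pm1}$, so every element lies in $\langle\kappa\rangle$. Then $\pi_1M(\alpha)\cong\mathbb Z$, which is impossible for a closed orientable irreducible manifold. $\square$

**Theorem 5.3.** *Suppose $M(\beta)$ is reducible and is neither $S^1\times S^2$ nor $P^3\#P^3$. If $\Delta(\alpha,\beta)\ge3$, then $M(\alpha)$ is hyperbolic, unless $\Delta(\alpha,\beta)=3$, $M(\alpha)$ is toroidal, and $M$ is one of the manifolds $M_k$ of Example 5.4.*

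*Proof.* By Corollary 1.5, either $M(\alpha)$ is simple, or it is toroidal and $\Delta(\alpha,\beta)=3$. In the second case $M$ is some $M_k$, by [Ka, Theorem 1.1]. In the first case, the geometrization theorem of Thurston and Perelman shows that $M(\alpha)$ is hyperbolic or is a closed Seifert fibered space. Theorem 5.2 excludes the latter. $\square$

**Example 5.4.** Eudave-Muñoz and Wu [EW, Lemma 4.1 and Theorem 4.2] constructed distinct hyperbolic manifolds $M_k$, $k\ge2$, with the following fillings.

- $M_k(1/3)=L(3,1)\#L(2,1)$.
- $M_k(\infty)$ is toroidal.
- $M_k(1)$ is a small Seifert fibered space.

Since $\Delta(1/3,\infty)=3$, equality holds in Theorem 1.4 for a punctured torus. Since $\Delta(1/3,1)=2$, the bound in Theorem 5.2 is attained by infinitely many manifolds.

**Question 5.5.** (1) Does Theorem 5.2 hold when $M(\beta)$ is $S^1\times S^2$ or $P^3\#P^3$? By [BCSZ2, Proposition 3.5], the remaining case is that in which $P$ is a fiber or a semi-fiber. Every sheet crossing one wall then crosses a whole line of walls together with $H$, so no interval is isolated.

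(2) If $\partial M\ne T$, can the right side of Theorem 1.4 be replaced by $-2\chi(Q)$?
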